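\documentclass{amsart}
\usepackage{amssymb, hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\bbK}{\mathbb K}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\Inn}{\overline{\operatorname{Inn}}_0}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Minimal flows and C*-algebras]{Universal minimal flows of automorphism groups of C*-algebras}
\author{Claude}
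\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the universal minimal flow of the automorphism group of every strongly self-absorbing C*-algebra. It is a point if the algebra is finite, and the state space if the algebra is infinite. In particular the Jiang-Su algebra $\cZ$ is the limit of a Fra\"iss\'e class with the approximate Ramsey property. Along the way we characterize the separable nuclear $\cZ$-stable C*-algebras whose unitary group is amenable in norm. We also show that $\Aut(\cO_2)$ is not a universal Polish group.
\end{abstract}
\maketitle

\section{Introduction}

A topological group is \emph{extremely amenable} if it fixes a point whenever it acts continuously on a compact space. For the automorphism group of a Fra\"iss\'e limit, this property amounts to a Ramsey theorem for the underlying class \cite{KPT}, \cite{MT}. When it fails, the failure is measured by the \emph{universal minimal flow} $M(G)$ of the group $G$.

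Eagle, Farah, Hart, Kadets, Kalashnyk and Lupini \cite{EFHKKL} exhibited the Jiang-Su algebra $\cZ$, the UHF algebras and the hyperfinite II$_1$ factor as Fra\"iss\'e limits. In the last two cases, and for certain AF algebras, they obtained extreme amenability and Ramsey theorems from concentration of measure on matrix groups. This method does not reach $\cZ$. They asked whether $\Aut(D)$ is extremely amenable for every strongly self-absorbing $D$, and repeated Sabok's question \cite[Question 9.1]{Sabok} whether $\Aut(\cO_2)$ is a universal Polish group \cite[Problems 7.3 and 7.4]{EFHKKL}. Further Fra\"iss\'e constructions were given in \cite{Masumoto}, \cite{Ghasemi} and \cite{JV}, the last of which treats the Razak-Jacelon algebra $\cW$. Extreme amenability of $\Aut(\cZ)$ and $\Aut(\cW)$ is listed as open in \cite[Problem 5.5]{Vignati}.

The closest earlier results concern amenability of unitary groups. Alekseev, Schmidt and Thom \cite{AST} conjectured that the unitary group of a unital separable C*-algebra is amenable in norm exactly when the algebra is nuclear and all of its nonzero quotients have tracial states. These conditions are known to be necessary. They proved the conjecture for inductive limits of one-dimensional NCCW complexes, which shows that $\Aut(\cZ)$ is amenable. Ozawa \cite{Ozawa2} proved amenability in the weaker uniform $2$-norm for unital simple finite nuclear $\cZ$-stable algebras.

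Here we settle both problems from \cite{EFHKKL}. For every strongly self-absorbing $D$, with state space $S(D)$, we show (Theorem \ref{thm:ssa}) that
\[
M(\Aut(D))=\begin{cases}\text{a point}&\text{if $D$ is finite,}\\ S(D)&\text{if $D$ is infinite.}\end{cases}
\]
It follows that the Fra\"iss\'e class of prime dimension drop algebras has the approximate Ramsey property. The finite case comes from a theorem on all separable nuclear $\cZ$-stable algebras (Theorem \ref{thm:Zstable}), which assumes neither simplicity, nor a unit, nor the UCT. That theorem also covers $\cW$, and it proves the above conjecture from \cite{AST} for $\cZ$-stable algebras. For stable nuclear algebras no regularity assumption is needed (Theorem \ref{thm:stable}). The infinite case comes from a theorem on all unital Kirchberg algebras (Theorem \ref{thm:Kirchberg}). Finally, Sabok's question has a negative answer for every simple unital C*-algebra (Theorem \ref{thm:universal}).

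Several ideas are borrowed. Our F\o lner sets are long random products, and a translation is absorbed by spreading it along the product, much as in the work on path groups of Malliavin and Malliavin \cite{MM} and Pestov \cite{Pestov2}. Combining almost invariant column isometries with semicircular elements is Ozawa's idea \cite{Ozawa2}, and the norm estimate that we add to it follows Powers \cite{Powers}. For Kirchberg algebras we adapt the homogeneity argument of \cite{FKK} and \cite{KOS}.

Section \ref{sec:prelim} fixes notation and collects the consequences of nuclearity that we need. Section \ref{sec:measures} explains how amenability improves to extreme amenability. Sections \ref{sec:stable}, \ref{sec:Zstable} and \ref{sec:Kirchberg} treat stable, $\cZ$-stable and Kirchberg algebras in turn. The problems from \cite{EFHKKL} are answered in Section \ref{sec:ssa}, and the Ramsey theorem is in Section \ref{sec:Ramsey}. Section \ref{sec:future} records what remains open.

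\section{Flows and unitary groups}\label{sec:prelim}

A \emph{flow} of a topological group $G$ is a nonempty compact Hausdorff space with a continuous action of $G$. The group is \emph{amenable} if every flow has an invariant Radon probability measure. In that case every affine flow has a fixed point. The flow $M(G)$ is the minimal flow, unique up to isomorphism, that maps equivariantly to every flow. By compactness, elements of $G$ near the identity move all points of a given flow uniformly little.

For a C*-algebra $A$, let $\tilde A$ be $A$ if $A$ is unital and the unitization of $A$ otherwise. Unitary groups carry the norm topology, and $\Aut(A)$ carries the topology of pointwise norm convergence.

\begin{defn}
\begin{enumerate}
\item $U_0(A)$ is the subgroup of $U(\tilde A)$ generated by the elements $e^{ih}$ with $h\in A_\sa$, and $\Inn(A)$ is the closure of $\Ad U_0(A)$ in $\Aut(A)$.
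\item $A^0$ is the set of self-adjoint elements in the closed linear span of the commutators of $A$, and $N(A)$ is the closed subgroup of $U_0(A)$ generated by the elements $e^{ih}$ with $h\in A^0$.
\item $A$ has the \emph{quotient tracial state property} (QTS) if every nonzero unital quotient of $A$ has a tracial state.
\end{enumerate}
\end{defn}

The group $U_0(A)$ is the identity component of the group of unitaries in $1+A$. The algebra $A$ has QTS if and only if $\tilde A$ does. If $A$ has no tracial state, then $A^0=A_\sa$ by the Hahn-Banach theorem and the Jordan decomposition, and so $N(A)=U_0(A)$.

\begin{lem}\label{lem:N}
The subgroup $N(A)$ is normal and $U_0(A)/N(A)$ is abelian. If $h,k\in A_\sa$ and $h-k\in A^0$, then $e^{ih}e^{-ik}\in N(A)$.
\end{lem}

\begin{proof}
For $u\in U_0(A)$ and $h\in A_\sa$ we have $uhu^*-h=[u-1,hu^*]\in A^0$. Thus $A^0$ is invariant under conjugation, and $N(A)$ is normal. If $h-k\in A^0$, then Trotter's formula $e^{ih}=\lim_n(e^{i(h-k)/n}e^{ik/n})^n$ shows that $e^{ih}\in N(A)e^{ik}$. Taking $k=uhu^*$ shows that the quotient is abelian.
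\end{proof}

For a tuple $a=(a_1,\dots,a_n)$ in a C*-algebra, put
\[
\|a\|_c=\Big\|\sum_i a_i^*a_i\Big\|^{1/2},\qquad \|a\|_r=\Big\|\sum_i a_ia_i^*\Big\|^{1/2},\qquad au=(a_1u,\dots,a_nu).
\]
The next fact is due to Kishimoto and Sakai and to Sato. We quote it from \cite[Theorem 2.2]{Ozawa2}.

\begin{fact}\label{fact:columns}
Let $B$ be unital and nuclear, let $E\subseteq U(B)$ be finite, and let $\eps>0$. There are $n$, a nonempty finite set $F\subseteq B^n$, and permutations $\rho_u$ of $F$ for $u\in E$, such that $\sum_i a_i^*a_i=1$ and $\|au-\rho_u(a)\|_c<\eps$ for all $a\in F$ and $u\in E$.
\end{fact}

We call such an $F$ an \emph{$(E,\eps)$-family}. The associated map
\[
\Theta_F(x)=\frac1{|F|}\sum_{a\in F}\sum_i a_i^*xa_i
\]
satisfies
\begin{equation}\label{eq:central}
\|[\Theta_F(x),u]\|\le 2\eps\|x\|\qquad(x\in B,\ u\in E).
\end{equation}

\begin{fact}[{\cite[Theorem 1]{Ozawa1}}]\label{fact:Dixmier}
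Let $B$ be unital with QTS, and let $x\in B$ satisfy $\sup_\tau|\tau(x)|<\eps$, where $\tau$ ranges over the tracial states. Then there are unitaries $w_1,\dots,w_k\in B$ with $\|\frac1k\sum_l w_lxw_l^*\|<\eps$.
\end{fact}

Averaging preserves traces and does not increase norms. Hence, by iteration, one list of unitaries can be made to work for finitely many elements at once. This gives the following variant of \cite[Corollary 2.3]{Ozawa2}.

\begin{lem}\label{lem:balanced}
Let $B$ be unital and nuclear with QTS. Let $E\subseteq U(B)$ and $H\subseteq B$ be finite, suppose that all tracial states vanish on $H$, and let $\eps>0$. There is an $(E,\eps)$-family $F$ such that, for all $a\in F$, $u\in E$ and $h\in H$,
\[
\Big\|\sum_i a_ia_i^*-1\Big\|<\eps,\qquad \Big\|\sum_i a_iha_i^*\Big\|<\eps,\qquad \|au-\rho_u(a)\|_r<\eps .
\]
\end{lem}

\begin{proof}
Start with any $(E,\eps)$-family. All tracial states vanish on $\sum_i a_ia_i^*-1$ and on $\sum_i a_iha_i^*$. If $d=au-\rho_u(a)$, then they are bounded by $\|d\|_c^2<\eps^2$ on $\sum_i d_id_i^*$. Choose $w_1,\dots,w_k$ as in Fact \ref{fact:Dixmier} for all of these elements, with bounds $\eps$, $\eps$ and $\eps^2$ respectively. Now replace each $a$ by the tuple $(k^{-1/2}w_la_i)_{l,i}$. This does not change any column norm.
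\end{proof}

\begin{lem}\label{lem:dense}
If $A$ is nuclear with QTS, then $\Ad N(A)$ is dense in $\Inn(A)$.
\end{lem}

\begin{proof}
It suffices to approximate $\Ad e^{ih}$, for $h\in A_\sa$, on a finite set $E\subseteq U(\tilde A)$. Take an $(E,\eps)$-family $F$ in $\tilde A$ as in Lemma \ref{lem:balanced}, and put
\[
r=\frac1{|F|}\sum_{a\in F}\sum_i a_ia_i^*-1,\qquad k=\Theta_F(h)-\tfrac12(hr+rh).
\]
Then $\|r\|<\eps$, $k\in A_\sa$ and $h-k\in A^0$, so $e^{ih}e^{-ik}\in N(A)$. By \eqref{eq:central}, $\|[k,u]\|\le4\eps\|h\|$ for $u\in E$. Hence $\Ad(e^{ih}e^{-ik})$ is within $4\eps\|h\|$ of $\Ad e^{ih}$ on $E$.
\end{proof}

\section{Invariant measures}\label{sec:measures}

Glasner, Tsirelson and Weiss \cite{GTW} showed that a L\'evy group acts trivially on the support of any invariant measure of a flow. We prove a similar statement for $N(A)$. The proof uses no compact subgroups: a commutator identity takes the place of concentration of measure.

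\begin{thm}\label{thm:rigid}
Let $A$ be a C*-algebra with no nonzero finite-dimensional representation. If $\mu$ is an invariant Radon probability measure on a $U_0(A)$-flow $X$, then $N(A)$ fixes every point of the support of $\mu$.
\end{thm}

\begin{proof}
Let $\pi(u)f=f\circ u^{-1}$ be the associated strongly continuous representation on the real Hilbert space $L^2(\mu)$. Call a bounded real Borel function $f$ on $X$ \emph{$L$-Lipschitz} if $|f(ux)-f(x)|\le L\|u-1\|$ for all $u\in U_0(A)$ and $x\in X$. If $f$ is continuous, then
\[
x\mapsto\inf_u\big(f(ux)+L\|u-1\|\big)
\]
is upper semicontinuous and $L$-Lipschitz, and it converges uniformly to $f$ as $L\to\infty$. So the Lipschitz functions are dense in $L^2(\mu)$.

For $h\in A_\sa$ let $\partial_h$ be the skew-adjoint generator of $t\mapsto\pi(e^{ith})$. If $f$ is $L$-Lipschitz, then the difference quotients $(\pi(e^{ith})f-f)/t$ are uniformly bounded by $L\|h\|$. Hence $f$ is in the domain of $\partial_h$ and $\|\partial_hf\|_\infty\le L\|h\|$. Since $\|e^{it(h+k)}-e^{ith}e^{itk}\|=O(t^2)$, we also have $\partial_{h+k}f=\partial_hf+\partial_kf$. Thus $h\mapsto\partial_hf$ extends to a bounded complex-linear map $T_f\colon A\to L^\infty(\mu)$.

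Fix Lipschitz functions $f$ and $g$, and define $\omega\in A^*$ by $\omega(x)=\int f\,T_g(x)\,d\mu$. We claim that $\omega$ vanishes on commutators. Let $h,k\in A_\sa$, and put $u_t=e^{ith}$ and $k_t=u_tku_t^*$. From $\pi(u_t)\partial_k=\partial_{k_t}\pi(u_t)$ we get
\[
\langle\partial_kf,\pi(u_{-t})g\rangle=-\langle\pi(u_t)f,\partial_{k_t}g\rangle .
\]
Both sides are differentiable at $t=0$, and differentiating gives
\[
\langle f,\partial_{i[h,k]}g\rangle=\langle\partial_kf,\partial_hg\rangle-\langle\partial_hf,\partial_kg\rangle.
\]
By bilinearity,
\begin{equation}\label{eq:comm}
i\,\omega([x,y])=\int\big(T_f(y)T_g(x)-T_f(x)T_g(y)\big)\,d\mu
\end{equation}
for all $x,y\in A$. Extend $\omega$, $T_f$ and $T_g$ to weak*-continuous maps on $A^{**}$ with the same norms. Both sides of \eqref{eq:comm} are separately weak*-continuous, so the identity holds on $A^{**}$.

For a finite family $(x_\alpha)$ in $A^{**}$ put
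\[
w(x_\alpha)=\sup\Big\{\Big\|\sum_\alpha c_\alpha x_\alpha\Big\|:c_\alpha\in\mathbb C,\ \sum_\alpha|c_\alpha|^2\le1\Big\}.
\]
Testing against a countable dense set of coefficients shows that $\sum_\alpha|T_f(x_\alpha)|^2\le\|T_f\|^2w(x_\alpha)^2$ almost everywhere, and likewise for $g$. So \eqref{eq:comm} and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq:weak}
\Big|\sum_\alpha\omega([x_\alpha,y_\alpha])\Big|\le2\|T_f\|\|T_g\|\,w(x_\alpha)\,w(y_\alpha).
\end{equation}

By the hypothesis on $A$, the algebra $A^{**}$ has no finite type I summand. It therefore contains a unital copy of $M_n(\mathbb C)$ for every $n$. Let $(z_\alpha)$ list the $n^2$ matrix units, each multiplied by $n^{-1/2}$. Then $\sum_\alpha z_\alpha z_\alpha^*=1$ and $w(z_\alpha)=w(z_\alpha^*)\le n^{-1/2}$. For $x,y\in A$ we have
\[
[x,y]=\sum_\alpha[xz_\alpha,z_\alpha^*y]-\sum_\alpha[yxz_\alpha,z_\alpha^*].
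\]
By \eqref{eq:weak}, $|\omega([x,y])|\le4\|T_f\|\|T_g\|\|x\|\|y\|/n$. Letting $n\to\infty$ proves the claim.

Now let $h\in A^0$. We have shown that $\langle f,\partial_hg\rangle=0$ for all Lipschitz $f$ and $g$. By density, $\partial_hg=0$ for all Lipschitz $g$, and so $\pi(e^{ih})=1$. Every continuous function on $X$ then agrees with its translate by $e^{ih}$ on the support of $\mu$. Hence $e^{ih}$ fixes the support pointwise, and the theorem follows.
\end{proof}

\section{Stable algebras}\label{sec:stable}

We first give a criterion for amenability that will be used both here and in the next section. It asks for random unitaries whose laws are almost invariant under \emph{conjugation}, and whose partial products average out the given elements.

\begin{defn}\label{def:system}
Let $H$ be a finite set of self-adjoint contractions in a C*-algebra $B$, and let $\delta>0$. An \emph{$(H,\delta)$-system} in $B$ consists of an integer $m>1/\delta$, a nonempty finite set $\Omega$, and elements $S_j(\omega)\in B_\sa$ for $1\le j\le m$ and $\omega\in\Omega$, such that the following hold for every $h\in H$.
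\begin{enumerate}
\item[(S1)] For all $1\le j,l\le m$ there is a permutation $\rho$ of $\Omega$ with
\[
\|e^{ilh/m}S_j(\omega)e^{-ilh/m}-S_j(\rho(\omega))\|<\delta/m\qquad(\omega\in\Omega).
\]
\item[(S2)] For all $\omega_1,\dots,\omega_m\in\Omega$, the unitaries $V_j=e^{iS_1(\omega_1)}\cdots e^{iS_j(\omega_j)}$ satisfy
\[
\Big\|\sum_{j=1}^kV_jhV_j^*\Big\|<\delta m\qquad(1\le k\le m).
\]
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:criterion}
Let $\Delta$ be a dense subset of the unit ball of $A^0$. If $A$ contains an $(H,\delta)$-system for every finite $H\subseteq\Delta$ and every $\delta>0$, then $U_0(A)$ is amenable.
\end{prop}

\begin{proof}
Fix an $(H,\delta)$-system. For $\bar\omega\in\Omega^m$ put $v_j=e^{iS_j(\omega_j)}$ and $g(\bar\omega)=v_1\cdots v_m$. We claim that for each $h\in H$ there is a permutation $\rho$ of $\Omega^m$ such that
\begin{equation}\label{eq:Folner}
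\|e^{ih}g(\bar\omega)-g(\rho(\bar\omega))\|\le4\delta\qquad(\bar\omega\in\Omega^m).
\end{equation}
Let $\rho$ act on the $j$th coordinate by the permutation given by (S1) for $l=m-j+1$. Write $v_j'$ and $V_j'$ for the unitaries associated with $\rho(\bar\omega)$, and put $w=e^{ih/m}$. Taking the factors in increasing order of $j$, we have
\[
e^{ih}g(\bar\omega)=\prod_{j=1}^m\big(w^{m-j+1}v_jw^{-(m-j+1)}\big)\,w .
\]
By (S1), this is within $\delta$ of
\[
v_1'w\,v_2'w\cdots v_m'w=P_m\,g(\rho(\bar\omega)),
\]
where $P_0=1$, $P_k=e^{ih_1/m}\cdots e^{ih_k/m}$ and $h_j=V_j'hV_j'^*$.

Put $s_k=(h_1+\dots+h_k)/m$, so that $\|s_k\|<\delta$ by (S2). The difference $P_k-P_{k-1}$ has norm at most $1/m$, and it is within $1/m^2$ of $iP_{k-1}(s_k-s_{k-1})$. Summation by parts gives
\[
\|P_m-1\|\le\frac1m+\Big\|P_{m-1}s_m-\sum_{k=1}^{m-1}(P_k-P_{k-1})s_k\Big\|\le3\delta .
\]
This proves \eqref{eq:Folner}.

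Let $X$ be a $U_0(A)$-flow and fix $x_0\in X$. Let $\mu_{H,\delta}$ be the average of the point masses at $g(\bar\omega)x_0$, over $\bar\omega\in\Omega^m$. By \eqref{eq:Folner}, any cluster point of these measures, as $H$ increases and $\delta\to0$, is invariant under $e^{ih}$ for all $h\in\Delta$. It is therefore invariant under $N(A)$. The $N(A)$-invariant probability measures thus form a nonempty compact convex set, on which the abelian group $U_0(A)/N(A)$ acts affinely. The Markov-Kakutani theorem provides a fixed point.
\end{proof}

Systems may be constructed in a larger algebra and then moved back. We fix a free ultrafilter $\cU$ on $\mathbb N$ and write $A_\cU$ for the norm ultrapower of $A$.

\begin{lem}\label{lem:transfer}
Suppose that $B$ contains an $(H,\delta)$-system.
\begin{enumerate}
\item If $A$ is an ideal of $B$ and $H\subseteq A$, then $A$ contains an $(H,\delta)$-system.
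\item If $\Phi\colon B\to A_\cU$ is a *-homomorphism and $\Phi(H)\subseteq A$, then $A$ contains a $(\Phi(H),\delta)$-system.
\end{enumerate}
\end{lem}

\begin{proof}
A system is defined by finitely many strict inequalities.

(1) Let $(e_\lambda)$ be an approximate unit of $A$, and replace each $S=S_j(\omega)$ by $e_\lambda Se_\lambda$. Since $e^{ith}-1\in A$ for $h\in H$, we have $\|[e^{ith},e_\lambda]\|\to0$. So (S1) holds for large $\lambda$. For $x\in A$ we have $e_\lambda Se_\lambda x\to Sx$, and hence $\exp(ie_\lambda Se_\lambda)x\to e^{iS}x$. The new elements $V_jhV_j^*$ therefore converge in norm to the old ones, and (S2) holds for large $\lambda$.

(2) Lift each $\Phi(S_j(\omega))$ to a bounded sequence in $A_\sa$. The $n$th terms of these sequences form a system for $\cU$-almost every $n$.
\end{proof}

We write $\bbK$ for the algebra of compact operators on $\ell^2$.

\begin{thm}\label{thm:stable}
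If $A$ is stable and nuclear, then $U_0(A)$ is extremely amenable in the norm topology.
\end{thm}

\begin{proof}
A stable algebra has no tracial state. So $N(A)=U_0(A)$, and $A$ has no nonzero finite-dimensional representation. By Theorem \ref{thm:rigid} it is enough to prove amenability.

Write $A=B\otimes\bbK$, and let $\Delta$ be the set of self-adjoint contractions in $\bigcup_rM_r(B)$. Let $H\subseteq\Delta$ be finite and let $\delta>0$. Replacing $B$ by some $M_r(B)$, we may assume that $H=H_0\otimes e_{00}$ with $H_0\subseteq B$. By Proposition \ref{prop:criterion} and Lemma \ref{lem:transfer}(1), it suffices to find an $(H,\delta)$-system in $\tilde B\otimes\bbK$.

Choose $m>1/\delta$. Let $\Omega\subseteq\tilde B^n$ be an $(E,\delta/4m)$-family, where
\[
E=\{e^{-ilh/m}:h\in H_0,\ 1\le l\le m\}.
\]
Label $mn$ distinct basis vectors, all different from the one labelled $0$, by the pairs $(j,i)$. For $a\in\Omega$ put
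\[
T_j(a)=\sum_ia_i\otimes e_{(j,i),0},\qquad S_j(a)=\tfrac\pi2\big(T_j(a)+T_j(a)^*\big).
\]
For $h\in H_0$, conjugation by $\exp(ilh\otimes e_{00}/m)$ sends $T_j(a)$ to $T_j(ae^{-ilh/m})$. Also $\|T_j(a)-T_j(b)\|=\|a-b\|_c$ for all tuples $a$ and $b$. This gives (S1).

To check (S2), fix $\omega_1,\dots,\omega_m\in\Omega$ and write $T_j=T_j(\omega_j)$. These are partial isometries with initial projection $p=1\otimes e_{00}$. Their range projections are orthogonal to each other and to $p$, and
\[
e^{iS_j(\omega_j)}=1-p-T_jT_j^*+i(T_j+T_j^*).
\]
It follows that $V_jhV_j^*=T_jhT_j^*$ for $h\in H$. These contractions are pairwise orthogonal, so each sum in (S2) has norm at most $1<\delta m$.
\end{proof}

In particular the unitization of $\cO_n\otimes\bbK$ has an amenable unitary group, a case left open in \cite{AST}.

\section{$\cZ$-stable algebras}\label{sec:Zstable}

In the presence of tracial states there is no room for many orthogonal copies of an element, and we replace orthogonality by freeness. Let $\ell_{j,r}$, for $j,r\in\mathbb N$, be isometries with orthogonal ranges generating $\cO_\infty$. Let $\cC$ be the unital C*-algebra generated by the free semicircular elements $\ell_{j,r}+\ell_{j,r}^*$.

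\begin{fact}[{\cite[Theorem 4.1]{Ozawa2}}]\label{fact:semicircular}
There is a unital embedding of $\cC$ into $\cZ_\cU$.
\end{fact}

\begin{lem}\label{lem:free}
Let $B$ be unital and nuclear with QTS. Let $H$ be a finite set of self-adjoint contractions in $B$ on which all tracial states vanish, and let $\delta>0$. Then $\cC\otimes B$ contains a $(1\otimes H,\delta)$-system.
\end{lem}

\begin{proof}
Let $\sigma$ be the semicircle law on $[-2,2]$. Its Fourier transform is $J_1(2\lambda)/\lambda$, where $J_1$ is the Bessel function. So we may fix $\lambda>0$ with $\int e^{i\lambda t}\,d\sigma(t)=0$. Choose $m>1/\delta$ with $2\sqrt m<\delta m/2$. Then choose $0<\eps<1/2$ with
\begin{equation}\label{eq:eps}
6\lambda\eps<\delta/m,\qquad 2m\eps+4\lambda\eps m^2<\delta m/2 .
\end{equation}
Let $F\subseteq B^n$ be given by Lemma \ref{lem:balanced} for $H$, $\eps$ and $E=\{e^{-ilh/m}:h\in H,\ 1\le l\le m\}$. Put $\Omega=F\times F$, and let $\rho_u$ act on both coordinates.

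For $\omega=(a,b)\in\Omega$, let $c(\omega)=(c_r(\omega))_r$ list the real and imaginary parts of the $n^2$ elements $a_i^*b_k$, in a fixed order. For every $x\in B$,
\[
\sum_rc_r(\omega)\,x\,c_r(\omega)=\frac12\sum_kb_k^*\Big(\sum_ia_ixa_i^*\Big)b_k+\frac12\sum_ia_i^*\Big(\sum_kb_kxb_k^*\Big)a_i .
\]
Consequently
\begin{equation}\label{eq:cov}
\Big\|\sum_rc_r(\omega)^2-1\Big\|<\eps,\qquad\Big\|\sum_rc_r(\omega)\,h\,c_r(\omega)\Big\|<\eps\quad(h\in H).
\end{equation}
For any tuples $x$ and $y$, the tuple $(x_i^*y_k)_{i,k}$ has column norm at most $\|x\|_r\|y\|_c$ and row norm at most $\|x\|_c\|y\|_r$. Members of $F$ have column norm $1$ and row norm at most $2$. So for $u\in E$, the tuple with entries
\[
(a_iu)^*(b_ku)-\rho_u(a)_i^*\rho_u(b)_k
\]
has row and column norms at most $3\eps$. Passing to real and imaginary parts gives
\begin{equation}\label{eq:conj}
\|u^*c(\omega)u-c(\rho_u(\omega))\|_c\le3\eps .
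\end{equation}

Define
\[
L_j(\omega)=\sum_r\ell_{j,r}\otimes c_r(\omega)\in\cO_\infty\otimes B,\qquad S_j(\omega)=\lambda\big(L_j(\omega)+L_j(\omega)^*\big)\in\cC\otimes B .
\]
Since $\|\sum_r\ell_{j,r}\otimes x_r\|=\|x\|_c$ for every tuple $x$, condition (S1) follows from \eqref{eq:conj} and \eqref{eq:eps}.

It remains to check (S2), which we do in $\cO_\infty\otimes B$. Fix $\omega_1,\dots,\omega_m\in\Omega$ and $h\in H$. Write $L_j$ for $L_j(\omega_j)$ and $h$ for $1\otimes h$. By \eqref{eq:cov}, the elements $T_j=L_j(L_j^*L_j)^{-1/2}$ are isometries with orthogonal ranges, and
\[
\|T_j-L_j\|\le\eps,\qquad\|T_j^*hT_j\|\le2\eps,\qquad T_j^*hT_k=0\quad(j\ne k).
\]
Put $p_j=T_jT_j^*$ and $q=1-\sum_jp_j$. Then $\|(1-q)h(1-q)\|\le2\eps$.

Put $y_j=\exp(i\lambda(T_j+T_j^*))$ and $Y_j=y_1\cdots y_j$, so that $\|Y_j-V_j\|\le2\lambda\eps m$. In the Toeplitz algebra generated by $T_j$, the compression of $(T_j+T_j^*)^k$ by $1-p_j$ is $1-p_j$ times the $k$th moment of $\sigma$. By the choice of $\lambda$,
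\[
(1-p_j)\,y_j\,(1-p_j)=0 .
\]
Thus $y_j$ maps the range of $1-p_j$ into the range of $p_j$. We have $q\le1-p_k$ and $p_k\le1-p_{k-1}$. So for $j<k$, induction shows that $y_{j+1}\cdots y_k$ maps the range of $q$ into the range of $p_{j+1}$. Hence $qy_{j+1}\cdots y_kq=0$, which says that the projections $q_j=Y_jqY_j^*$ are pairwise orthogonal.

For contractions $x_j$ we then have $\|\sum_{j\le k}q_jx_j\|\le\sqrt m$ and $\|\sum_{j\le k}x_jq_j\|\le\sqrt m$. The decomposition $h=qh+(1-q)hq+(1-q)h(1-q)$ now gives
\[
\Big\|\sum_{j=1}^kY_jhY_j^*\Big\|\le2\sqrt m+2m\eps .
\]
Replacing $Y_j$ by $V_j$ changes this sum by at most $4\lambda\eps m^2$. So (S2) follows from \eqref{eq:eps} and the choice of $m$.
\end{proof}

\begin{thm}\label{thm:Zstable}
For a separable nuclear $\cZ$-stable C*-algebra $A$, the following are equivalent:
\begin{enumerate}
\item $A$ has QTS,
\item $U_0(A)$ is amenable in the norm topology,
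\item $\Inn(A)$ is amenable,
\item $\Inn(A)$ is extremely amenable.
\end{enumerate}
If $A$ is unital, they are also equivalent to amenability of $U(A)$ in the norm topology.
\end{thm}

\begin{proof}
(1)$\Rightarrow$(2). Let $H$ be a finite subset of the unit ball of $A^0$, and let $\delta>0$. By Lemma \ref{lem:free} there is a $(1\otimes H,\delta)$-system in $\cC\otimes\tilde A$. By Lemma \ref{lem:transfer}(1) there is one in $\cC\otimes A$.

Since $A$ is $\cZ$-stable, there are *-homomorphisms $\theta_n\colon\cZ\otimes A\to A$ with $\theta_n(1\otimes a)\to a$ for all $a\in A$ \cite[Theorem 2.2]{TW}. Regard $\cC$ as a unital subalgebra of $\cZ_\cU$, by Fact \ref{fact:semicircular}. The formula
\[
(z_n)_n\otimes a\mapsto(\theta_n(z_n\otimes a))_n
\]
defines a *-homomorphism from the algebraic tensor product of $\cC$ and $A$ into $A_\cU$, and it sends $1\otimes a$ to $a$. It extends to $\cC\otimes A$ because $A$ is nuclear. By Lemma \ref{lem:transfer}(2), $A$ contains an $(H,\delta)$-system, and Proposition \ref{prop:criterion} applies.

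(2)$\Rightarrow$(3). The homomorphism $\Ad\colon U_0(A)\to\Inn(A)$ is continuous and has dense range.

(3)$\Rightarrow$(1). The group $\Inn(A)$ preserves every ideal, so it acts continuously and affinely on the state space of every nonzero unital quotient. A fixed state is invariant under $\Ad e^{ih}$ for every self-adjoint $h$ in the quotient, and is therefore tracial.

Clearly (4) implies (3). Conversely, assume (1)--(3), and let $\mu$ be an invariant measure on an $\Inn(A)$-flow. A $\cZ$-stable algebra has no nonzero finite-dimensional representation, so $\Ad N(A)$ fixes the support of $\mu$ pointwise by Theorem \ref{thm:rigid}. By Lemma \ref{lem:dense}, so does $\Inn(A)$.

Finally let $A$ be unital. Amenability of $U(A)$ implies (1), again by considering state spaces. It follows from (2) because $U(A)/U_0(A)\cong K_1(A)$ is abelian \cite{Jiang}.
\end{proof}

\section{Kirchberg algebras}\label{sec:Kirchberg}

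Throughout this section $A$ is a unital Kirchberg algebra, that is, a unital separable simple nuclear purely infinite C*-algebra. We represent $A$ irreducibly on a Hilbert space $\mathcal H$, and write $\omega_\eta$ for the state given by a unit vector $\eta$. Note that $A$ contains no nonzero compact operator. The group $\Inn(A)$ acts on $S(A)$ by $\alpha\cdot\varphi=\varphi\circ\alpha^{-1}$. We use the following standard results.

\begin{fact}\label{fact:standard}
\begin{enumerate}
\item (Kadison; \cite[Theorem 2.7.5]{Pedersen}) If $T\in B(\mathcal H)$ is self-adjoint and $V\subseteq\mathcal H$ is finite-dimensional, then some $t\in A_\sa$ with $\|t\|\le2\|T\|$ agrees with $T$ on $V$.
\item (Glimm; \cite[Lemma 1.4.11]{BO}) If $V\subseteq\mathcal H$ is finite-dimensional, then the states $\omega_\zeta$ with $\zeta\perp V$ are weak* dense in $S(A)$.
\item (Cuntz \cite{Cuntz}) In a unital purely infinite simple C*-algebra $B$, nonzero projections with the same $K_0$-class are equivalent, and $U(B)/U_0(B)\cong K_1(B)$.
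\item (Zhang; \cite[Proposition 4.1.3]{Rordam}) A separable nonunital purely infinite simple C*-algebra is stable.
\end{enumerate}
\end{fact}

We also use the fact that the inclusion of a nonzero hereditary subalgebra into $A$ induces an isomorphism on $K$-theory.

\begin{lem}\label{lem:transitive}
For unit vectors $\eta,\eta'$ there is $w\in U_0(A)$ with $w\eta=\eta'$ and $\|w-1\|\le\pi\|\eta-\eta'\|$.
\end{lem}

\begin{proof}
On a two-dimensional subspace containing both vectors, the element of $\mathrm{SU}(2)$ sending $\eta$ to $\eta'$ has the form $e^{iT}$, where $T$ is self-adjoint and $\|T\|\le\frac\pi2\|\eta-\eta'\|$. Apply Fact \ref{fact:standard}(1) and put $w=e^{it}$.
\end{proof}

The next lemma is a version of \cite[Property 1.2]{KOS} that is uniform in the pure state. The proof follows \cite{FKK} and \cite{KOS}, with the uniformity supplied by Fact \ref{fact:columns}.

\begin{lem}\label{lem:homogeneous}
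For every finite $E\subseteq U(A)$ and $\eps>0$ there are a finite $Q\subseteq A$ and $\delta>0$ with the following property. If $\eta,\eta'$ are unit vectors and $|\omega_\eta(x)-\omega_{\eta'}(x)|<\delta$ for $x\in Q$, then there is $w\in U_0(A)$ with $w\eta=\eta'$ and $\|[w,u]\|<\eps$ for $u\in E$.
\end{lem}

\begin{proof}
Let $F$ be an $(E,\eps')$-family, where $16\pi\eps'=\eps$. Write $\Theta_F(x)=\sum_{i=1}^nb_i^*xb_i$ with $\sum_ib_i^*b_i=1$. Put $Q=\{b_j^*b_i:i,j\le n\}$, and choose $\delta$ with $16\pi^2n\sqrt\delta<\eps$.

Given $\eta$ and $\eta'$, use Fact \ref{fact:standard}(2) to find a unit vector $\zeta$ orthogonal to $Q\eta\cup Q\eta'$ such that $\omega_\zeta$ is within $2\delta$ of both $\omega_\eta$ and $\omega_{\eta'}$ on $Q$. By symmetry, it suffices to find $w\in U_0(A)$ with $w\eta=\zeta$ and $\|[w,u]\|<\eps/2$ for $u\in E$.

Put $\zeta_\pm=\eta\pm\zeta$. Then $|\langle b_i\zeta_+,b_j\zeta_-\rangle|\le2\delta$ for all $i,j$. The positive operators $R_\pm=\sum_i\langle\,\cdot\,,b_i\zeta_\pm\rangle b_i\zeta_\pm$ have rank at most $n$, and $\Tr(R_+R_-)\le4n^2\delta^2$. Let $P$ be the spectral projection of $R_-$ for $[\delta,\infty)$. Since $P\le\delta^{-1}R_-$,
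\begin{gather*}
\sum_i\|Pb_i\zeta_+\|^2=\Tr(PR_+)\le4n^2\delta,\\
\sum_i\|(1-P)b_i\zeta_-\|^2=\Tr((1-P)R_-)\le n\delta .
\end{gather*}
Choose $t\in A_\sa$ with $\|t\|\le2$ that agrees with $P$ on all the vectors $b_i\zeta_\pm$, and put $k=\Theta_F(t)$. Then $\|k\zeta_+\|$ and $\|(k-1)\zeta_-\|$ are at most $2n\sqrt\delta$. So $w_0=e^{i\pi k}$ satisfies $\|w_0\zeta_\pm\mp\zeta_\pm\|\le2\pi n\sqrt\delta$, and hence $\|w_0\eta-\zeta\|\le2\pi n\sqrt\delta$. By \eqref{eq:central}, $\|[w_0,u]\|\le4\pi\eps'=\eps/4$ for $u\in E$.

Lemma \ref{lem:transitive} gives $w_1\in U_0(A)$ with $w_1w_0\eta=\zeta$ and $\|w_1-1\|\le2\pi^2n\sqrt\delta<\eps/8$. Take $w=w_1w_0$.
\end{proof}

\begin{lem}\label{lem:stabilizer}
For a unit vector $\xi$, the group $\{u\in U_0(A):u\xi=\xi\}$ is extremely amenable.
\end{lem}

\begin{proof}
Consider the hereditary subalgebra $J=\{x\in A:x\xi=x^*\xi=0\}$. By Fact \ref{fact:standard}(1), for every $\eta\perp\xi$ there is a self-adjoint $x\in J$ with $x\eta=\eta$. So $J\neq0$, and a unit for $J$ would be the projection onto $\xi^\perp$. This is impossible, since $A$ contains no rank-one projection. Thus $J$ is a nonunital Kirchberg algebra, and it is stable by Fact \ref{fact:standard}(4).

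Suppose that $u\in U_0(A)$ fixes $\xi$. Then $u\in1+J$, and the class of $u$ in $K_1(J)\cong K_1(A)$ is zero. As $J$ is stable, this implies $u\in U_0(J)$. The group in question is therefore $U_0(J)$, and Theorem \ref{thm:stable} applies.
\end{proof}

\begin{lem}\label{lem:minimal}
The flow $S(A)$ is minimal.
\end{lem}

\begin{proof}
Let $Y\subseteq S(A)$ be nonempty, closed and invariant, and fix $\psi\in Y$. We first show that for every projection $p\neq0$ and every $\eps>0$ there is $\varphi\in Y$ with $\varphi(p)>1-\eps$. We may assume $p\ne1$.

There are arbitrarily many orthogonal nonzero projections in $A$, so some nontrivial projection $q$ satisfies $\psi(q)<\eps$. Shrinking $q$, we may assume that it is equivalent to $1-p$. By Fact \ref{fact:standard}(3), $p$ is then equivalent to $1-q$, so $upu^*=1-q$ for some unitary $u$. Multiplying $u$ on the right by a unitary in $pAp+(1-p)$ with the opposite $K_1$-class, we may assume that $u\in U_0(A)$. Now take $\varphi=\psi\circ\Ad u$.

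Let $x\ge0$ have norm one. The hereditary subalgebra generated by $(x-1+\eps)_+$ contains a projection $p\ne0$, and $pxp\ge(1-\eps)p$. For $\varphi$ as above, $\varphi(x)\ge(1-\eps)^2-2\sqrt\eps$. Hence $\sup_{\varphi\in Y}\varphi(x)=1$ for every such $x$, and by the Hahn-Banach theorem the closed convex hull of $Y$ is $S(A)$. By Milman's theorem $Y$ contains all pure states. These are dense by Fact \ref{fact:standard}(2), so $Y=S(A)$.
\end{proof}

We now pass from an extremely amenable stabilizer to the universal minimal flow, following a pattern familiar from \cite{KPT} and \cite{MNT}.

\begin{thm}\label{thm:Kirchberg}
For every unital Kirchberg algebra $A$, the universal minimal flow of $\Inn(A)$ is the state space $S(A)$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:minimal}, it suffices to map $S(A)$ equivariantly into an arbitrary flow $X$. Fix a unit vector $\xi$. By Lemma \ref{lem:stabilizer} there is $x_0\in X$ fixed by $\Ad u$ whenever $u\in U_0(A)$ and $u\xi=\xi$. In view of Lemma \ref{lem:transitive}, the formula
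\[
\Phi(u\xi)=(\Ad u)\cdot x_0\qquad(u\in U_0(A))
\]
defines a map on the whole unit sphere of $\mathcal H$. It satisfies $\Phi(w\eta)=(\Ad w)\cdot\Phi(\eta)$ for $w\in U_0(A)$.

Let $W$ be an entourage of $X$. There are a finite $E\subseteq U(A)$ and $\eps>0$ such that $(x,(\Ad w)\cdot x)\in W$ for all $x\in X$ whenever $\|[w,u]\|<\eps$ for $u\in E$. Let $Q$ and $\delta$ be given by Lemma \ref{lem:homogeneous}. If $\omega_\eta$ and $\omega_{\eta'}$ are within $\delta$ on $Q$, then $(\Phi(\eta),\Phi(\eta'))\in W$.

It follows that $\omega_\eta\mapsto\Phi(\eta)$ is well defined and uniformly continuous for the weak* uniformity. Its domain is dense, so it extends to a continuous map $S(A)\to X$. The extension is equivariant for $\Ad U_0(A)$, and hence for $\Inn(A)$.
\end{proof}

\section{Strongly self-absorbing algebras}\label{sec:ssa}

A unital separable C*-algebra $D\ne\mathbb C$ is \emph{strongly self-absorbing} if the map $d\mapsto d\otimes1$ is approximately unitarily equivalent to an isomorphism $D\to D\otimes D$. Such an algebra is simple and nuclear, and it is either stably finite with a unique tracial state or purely infinite \cite[Section 1]{TW}. It is $\cZ$-stable and $K_1$-injective \cite{Winter}. By \cite[Theorem 2.2]{DW}, each of its automorphisms is therefore a pointwise limit of $\Ad u_t$ along a path of unitaries with $u_0=1$. In other words, $\Aut(D)=\Inn(D)$.

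\begin{thm}\label{thm:ssa}
Let $D$ be a strongly self-absorbing C*-algebra.
\begin{enumerate}
\item If $D$ is finite, then $\Aut(D)$ is extremely amenable.
\item If $D$ is infinite, then $\Aut(D)$ is not amenable, and its universal minimal flow is $S(D)$.
\end{enumerate}
\end{thm}

\begin{proof}
The algebra $D$ has QTS exactly when it is finite, and otherwise it is a Kirchberg algebra. Apply Theorems \ref{thm:Zstable} and \ref{thm:Kirchberg}.
\end{proof}

\begin{rmk}
A simple nonunital algebra has QTS vacuously. So $\Inn(A)$ is extremely amenable for every simple separable nonunital nuclear $\cZ$-stable $A$. This applies to $\cW$. All automorphisms of $\cW$ are approximately inner by unitaries of $\tilde\cW$ \cite{Jacelon}. Moreover $U(\tilde\cW)$ is connected, since $\cW$ has stable rank one and trivial $K_1$. Hence $\Aut(\cW)$ is extremely amenable.

The third algebra in \cite[Problem 5.5]{Vignati} is $\cZ_0$. Here $\Inn(\cZ_0)$ is extremely amenable but $\Aut(\cZ_0)$ is not. Indeed, by the classification in \cite{GL}, some automorphism interchanges the two generators of $K_0(\cZ_0)\cong\mathbb Z$.
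\end{rmk}

The action on the state space also answers Sabok's question. Let $H_+[0,1]$ be the Polish group of increasing homeomorphisms of $[0,1]$. It is extremely amenable by a theorem of Pestov \cite{Pestov1}. All of its strongly continuous unitary representations are trivial by a theorem of Megrelishvili \cite{Megrelishvili}.

\begin{thm}\label{thm:universal}
If $A$ is a simple unital C*-algebra, then every continuous homomorphism $\alpha\colon H_+[0,1]\to\Aut(A)$ is trivial. In particular, $\Aut(\cO_2)$ is not a universal Polish group.
\end{thm}

\begin{proof}
By extreme amenability there is an $\alpha$-invariant state. Let $(\pi,\xi)$ be its GNS representation. The formula $U_g\pi(a)\xi=\pi(\alpha_g(a))\xi$ defines a strongly continuous unitary representation, which must be trivial. Thus $\pi(\alpha_g(a))=U_g\pi(a)U_g^*=\pi(a)$ for all $g$ and $a$. Since $A$ is simple, $\pi$ is faithful.
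\end{proof}

\section{A Ramsey theorem for dimension drop algebras}\label{sec:Ramsey}

Let $\cK$ be the Fra\"iss\'e class from \cite[Section 4]{EFHKKL}. Its members are the prime dimension drop algebras, each with a faithful diffuse trace and a finite tuple of generators. Its embeddings are the unital trace-preserving ones. We need two facts from \cite[Lemmas 4.4 and 4.6]{EFHKKL}. First, every member of $\cK$ is the initial term of a chain in $\cK$ whose limit is $\cZ$. Second, any two trace-preserving embeddings of a member of $\cK$ into $\cZ$ are approximately unitarily equivalent.

For $A,B\in\cK$, let ${}^AB$ be the set of embeddings of $A$ into $B$. It carries the metric $\max_i\|\alpha(a_i)-\alpha'(a_i)\|$, where $\bar a=(a_1,\dots,a_k)$ is the tuple of generators of $A$. A \emph{coloring} is a $1$-Lipschitz map into $[0,1]$. The following statement is the approximate Ramsey property of \cite[Definition 3.3]{MT}.

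\begin{thm}
Let $A,B\in\cK$, let $P\subseteq{}^AB$ be finite, and let $\eps>0$. There is $C\in\cK$ such that for every coloring $\gamma$ of ${}^AC$ there is $\beta\in{}^BC$ with
\[
|\gamma(\beta\circ\alpha)-\gamma(\beta\circ\alpha')|<\eps\qquad(\alpha,\alpha'\in P).
\]
\end{thm}

\begin{proof}
Write $\cZ$ as the closure of the union of a chain $B=C_0\subseteq C_1\subseteq\cdots$ in $\cK$. Let $X$ be the set of colorings of $\cZ^k$, with the topology of pointwise convergence. It is an $\Aut(\cZ)$-flow. For a unitary $u\in\bigcup_nC_n$, let $O_u\subseteq X$ be the open set of those $\gamma$ for which the numbers $\gamma(u\alpha(\bar a)u^*)$, $\alpha\in P$, differ pairwise by less than $\eps$.

We claim that these sets cover $X$. By Theorem \ref{thm:ssa}, the orbit closure of any $\gamma\in X$ contains a fixed point $\gamma_0$. The embeddings in $P$ are approximately unitarily equivalent in $\cZ$, so $\gamma_0(\alpha(\bar a))$ does not depend on $\alpha\in P$. The automorphisms $\Ad u$ with $u\in\bigcup_nC_n$ are dense in $\Aut(\cZ)$, so $\gamma$ belongs to some $O_u$.

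By compactness there is $n$ such that the sets $O_u$ with $u\in C_n$ already cover $X$. Put $C=C_n$. The map $\varphi\mapsto\varphi(\bar a)$ identifies ${}^AC$ isometrically with a subset of $\cZ^k$, so every coloring of ${}^AC$ extends to an element of $X$. This extension lies in $O_u$ for some $u\in C$, and we let $\beta$ be the restriction of $\Ad u$ to $B$.
\end{proof}

\section{Future work}\label{sec:future}

We have not proved the conjecture of Alekseev, Schmidt and Thom in full, because our construction of systems needs either stability or $\cZ$-stability. Theorem \ref{thm:rigid} and Lemma \ref{lem:dense} need neither. A positive answer to the next problem would therefore show that $\Inn(A)$ is extremely amenable for every nuclear $A$ with QTS and no nonzero finite-dimensional representation.

\begin{problem}
Is $U_0(A)$ amenable in norm for every nuclear C*-algebra $A$ with QTS?
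\end{problem}

The extremely amenable groups in \cite[Proposition 5.1]{EFHKKL} are L\'evy groups. Our argument produces no compact subgroups, and so it does not decide the following.

\begin{problem}
Is $\Aut(\cZ)$ a L\'evy group?
\end{problem}

\end{document}
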